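\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\Fh}{{\mathfrak h}}
\newcommand{\Fk}{{\mathfrak k}}
\newcommand{\Fo}{{\mathfrak o}}
\newcommand{\Fp}{{\mathfrak p}}
\newcommand{\Fy}{{\mathfrak y}}
\newcommand{\RG}{{\mathrm G}}
\newcommand{\RI}{{\mathrm I}}
\newcommand{\RN}{{\mathrm N}}
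\newcommand{\RP}{{\mathrm P}}
\newcommand{\RU}{{\mathrm U}}
\newcommand{\RW}{{\mathrm W}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\cInd}{{\text{\rm c-Ind}}}
\newcommand{\Mat}{{\mathrm{Mat}}}
\newcommand{\Sw}{{\mathrm{Sw}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\def\bks{{\backslash}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{A Quantitative Local Converse Theorem for $p$-adic $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field with residue field of order $q$. By the Jacquet conjecture, now a theorem, a supercuspidal representation of $\GL_n(F)$ is determined by the gamma factors of its twists of rank at most $\left[\frac n2\right]$. We show that the gamma factors need not be known exactly: two unitarizable supercuspidal representations are equivalent as soon as the central values of their gamma factors, for unitarizable supercuspidal twists of these ranks, differ by at most $\frac1{10}$. This holds for every $n$ and every $F$. It rests on a sharp inequality, which bounds the operator norm distance between two representations by their gamma factors for tempered twists of rank $\left[\frac n2\right]$. For these twists and $q\ge3$, it suffices that the ratios of the central values lie in a closed arc shorter than one third of the unit circle, and one third is the best constant independent of $n$.
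\end{abstract}

\section{Introduction}

Let $F$ be a non-archimedean local field, of any characteristic, whose residue field has $q$ elements, and let $\pi$ be an irreducible generic representation of $\RG_n:=\GL_n(F)$, with $n\ge2$. For an irreducible generic representation $\tau$ of $\RG_k$ and a nontrivial additive character $\psi$ of $F$, Jacquet, Piatetski-Shapiro and Shalika (\cite{JPSS83}) defined a local gamma factor $\gamma(s,\pi\times\tau,\psi)$. The \emph{Local Converse Problem} asks how much one must know about these factors in order to recover $\pi$. Throughout the paper we put
\[
r=\left[\tfrac n2\right].
\]

Twists of rank at most $n-1$ suffice by the work of Henniart (\cite{H93}). For $n\ge3$, this was lowered to $n-2$ by Chen (\cite{Ch06}) and by Cogdell and Piatetski-Shapiro (\cite{CPS99}). The Jacquet conjecture predicted that rank at most $r$ suffices. By \cite[Section~2.4]{JNS15}, it amounts to the following statement.

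\begin{thm}[\cite{Cha19,JL18}]\label{thm:Jac}
Two irreducible unitarizable supercuspidal representations $\pi_1,\pi_2$ of $\RG_n$ are equivalent provided that $\gamma(s,\pi_1\times\tau,\psi)=\gamma(s,\pi_2\times\tau,\psi)$ for every irreducible supercuspidal representation $\tau$ of $\RG_k$ with $1\le k\le r$.
\end{thm}

Building on the finite field case (\cite{N14}), Jiang, Nien and Stevens (\cite[Theorem~1.5]{JNS15}) proved this under the assumption that $(\pi_1,\pi_2)$ has a special pair of Whittaker functions, and the case of prime $n$ was completed in \cite{ALSX16}. The general case is due to Chai and, independently, to Jacquet and Liu; Yan and Zhang (\cite{YZ23}) gave another proof. The rank $r$ cannot be lowered when $F$ has characteristic zero and residual characteristic greater than $n$ (\cite{ALST18,A23}), although smaller sets of twists suffice within certain families of representations (\cite{LS25,AHL26}).

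All these converse theorems assume that the gamma factors are exactly equal. We show that it is enough for them to be close, with a tolerance which is independent of $n$, of $F$ and of the conductors of the representations. For tempered $\tau$ of rank less than $n$, the numbers $\gamma(\frac12,\pi_i\times\tau,\psi)$ have absolute value $1$, so closeness can be measured on the unit circle.

\begin{defn}\label{def:R}
Let $\pi_1,\pi_2$ be irreducible unitarizable supercuspidal representations of $\RG_n$. For an irreducible generic representation $\tau$ of $\RG_k$, with $k<n$, put
\[
\rho(\tau):=\frac{\gamma(\frac12,\pi_1\times\tau,\psi)}{\gamma(\frac12,\pi_2\times\tau,\psi)}.
\]
The \emph{ratio set} $\CR=\CR(\pi_1,\pi_2)$ is the set of all $\rho(\tau)$, with $\tau$ an irreducible tempered representation of $\RG_r$.
\end{defn}

Our first result says that the ratio set controls the distance between the two representations, uniformly on the whole group.

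\begin{thm}\label{thm:norm}
Let $\pi_1,\pi_2$ be irreducible unitarizable supercuspidal representations of $\RG_n$, equipped with invariant inner products. There is a linear isometry $T$ from the space of $\pi_1$ onto that of $\pi_2$ such that, in the operator norm,
\begin{equation}\label{eqn:norm}
\sup_{g\in\RG_n}\|\pi_2(g)T-T\pi_1(g)\|\le2\,\inf_{c\in\BC}\,\sup_{z\in\CR}|z-c|.
\end{equation}
\end{thm}

The case $\CR=\{1\}$ gives Theorem~\ref{thm:Jac}, which is not used in the proof. The operator $T$ is the one which commutes with a mirabolic subgroup, and for it the constant $2$ is optimal for every $n$ and $F$ (Remark~\ref{rmk:sharp}).

The same method shows that the ratio set of two inequivalent representations is never small. We write $\bpi=3.14\ldots$, and we let $m$ be the least odd prime factor of $n$, with $m=\infty$ if $n$ is a power of $2$. All arcs are closed arcs of the unit circle.

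\begin{thm}\label{thm:gap}
With notation as above, the following hold.
\begin{enumerate}[(i)]
\item If $\CR(\pi_1,\pi_2)$ lies in an arc of length less than
\[
\min\left\{2\arctan\sqrt q,\ \bpi\left(1-\tfrac1m\right)\right\},
\]
then $\pi_1$ and $\pi_2$ are equivalent.
\item For every $n$ and $F$, there are inequivalent irreducible unitarizable supercuspidal representations of $\RG_n$ whose ratio set lies in an arc of length $\bpi(1-\frac1m)$.
\end{enumerate}
\end{thm}

The bound in (i) is always at least $2\arctan\sqrt2>1.91$. Let $\theta(n,F)$ be the optimal bound, that is, the infimum of the lengths of the arcs which contain the ratio set of some inequivalent pair.

\begin{cor}\label{cor:exact}
If $n$ is not a power of $2$ and $q\ge\cot^2\frac{\bpi}{2m}$, then $\theta(n,F)=\bpi(1-\frac1m)$. If $q\ge3$, then $\theta(n,F)\ge\frac{2\bpi}3$ for all $n$, with equality whenever $3$ divides $n$.
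\end{cor}

A tempered representation of $\RG_r$ may have as many as $r$ supercuspidal constituents, and errors in their gamma factors could accumulate. It therefore takes a further argument to obtain an absolute constant for the supercuspidal twists of Theorem~\ref{thm:Jac}.

\begin{thm}\label{thm:cusp}
Let $\pi_1,\pi_2$ be irreducible unitarizable supercuspidal representations of $\RG_n$. If
\[
\left|\gamma(\tfrac12,\pi_1\times\tau,\psi)-\gamma(\tfrac12,\pi_2\times\tau,\psi)\right|\le\tfrac1{10}
\]
for every irreducible unitarizable supercuspidal representation $\tau$ of $\RG_k$ with $1\le k\le\left[\frac n2\right]$, then $\pi_1$ and $\pi_2$ are equivalent.
\end{thm}

As in \cite{H93,Ch06,JNS15,JL18}, we apply the functional equation to Whittaker functions which agree on a mirabolic subgroup. There is one such subgroup, and hence one isometry $T_\ell$ from $\pi_1$ to $\pi_2$, for each line $\ell$ in $F^n$. The new idea is to compare these isometries as $\ell$ moves in a plane. A Plancherel formula for the stabilizer of the plane expresses the norm of a vector through restrictions of Whittaker functions to $\RG_r$, and on these restrictions $T_\ell$ acts with eigenvalues in $\CR$. This replaces the cell by cell comparison of the earlier proofs with a single identity, in which nothing is lost. It is carried out in Section~\ref{sec3}. In Section~\ref{sec4} we average the $T_\ell$ and use maximal simple types to prove Theorem~\ref{thm:gap}. Theorem~\ref{thm:cusp} is deduced in Section~\ref{sec5}, by way of the local Langlands correspondence and an estimate for Kloosterman sums.

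We do not determine $\theta(n,F)$ in every case; see Remark~\ref{rmk:end}.

\section{Basics on Whittaker models and gamma factors}\label{sec2}

We write $\Fo_F$, $\Fp_F$, $\Fk_F$ and $\varpi_F$ for the ring of integers, its maximal ideal, the residue field and a prime element of $F$, and similarly for finite extensions. We take $\psi$ trivial on $\Fp_F$ and nontrivial on $\Fo_F$. This loses nothing: Lemma~\ref{lem:basic} below holds for any $\psi$ and reduces us to equal central characters, in which case $\rho$ is independent of $\psi$. The standard basis of $F^n$ is $e_1,\ldots,e_n$, and $F^j$ is the span of $e_1,\ldots,e_j$. For $k<n$, we embed $\RG_k$ in the upper left corner of $\RG_n$. Right translation by $g$ is denoted by $R_g$. From now on, $\pi_1$ and $\pi_2$ are irreducible unitarizable supercuspidal representations of $\RG_n$.

\subsection{Whittaker models}\label{sec2.1}

Let $\RU_n$ be the group of upper triangular unipotent matrices, with its character $\psi_n(u)=\psi(\sum u_{j,j+1})$, and let $\CW(\pi,\psi_n)$ be the Whittaker model of a generic representation $\pi$. Let $\RP_n$ be the group of matrices with last row $(0,\ldots,0,1)$, and put $\CS_n=\cInd_{\RU_n}^{\RP_n}(\psi_n)$. Restriction of functions identifies $\CS_n$ with $\cInd_{\RU_{n-1}}^{\RG_{n-1}}(\psi_{n-1})$, and the inner product of $L^2(\RU_{n-1}\bks\RG_{n-1},\psi_{n-1})$ is $\RP_n$-invariant. We also put
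\[
N=\{u\in\RU_n\mid ue_j=e_j\text{ for }j\le r+1\}.
\]
The group $\RP_{r+1}$ normalizes $N$ and fixes $\psi_n|_N$.

\begin{thm}[{\cite[\S5]{BeZ76}}]\label{thm:BZ}
The following hold.
\begin{enumerate}[(i)]
\item $\CS_n$ is irreducible and $\dim\Hom_{\RU_n}(\CS_n,\psi_n)=1$. Hence, by Frobenius reciprocity, a $\RP_n$-invariant sesquilinear form on $\CS_n$ is unique up to a scalar.
\item If $\pi$ is irreducible and supercuspidal, then restriction to $\RP_n$ is a bijection $\CW(\pi,\psi_n)\to\CS_n$.
\item The space of $(N,\psi_n)$-coinvariants of $\CS_n$ is irreducible under $\RP_{r+1}$.
\end{enumerate}
\end{thm}

Let $w_n$ be the antidiagonal permutation matrix. The automorphism $g\mapsto w_n{}^tg^{-1}w_n$ preserves $\RU_n$, inverts $\psi_n$, and carries $\RP_n$ to
\[
\RP_n'=\{g\in\RG_n\mid ge_1=e_1\}.
\]
So (i) and (ii) also hold for $\RP'_n$. In particular, the norm given by $\|W\|^2=\int_{\RU_n\bks\RP'_n}|W|^2$ is $\RG_n$-invariant on $\CW(\pi_i,\psi_n)$, and there is a unique bijection
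\begin{equation}\label{eqn:T}
T:\CW(\pi_1,\psi_n)\to\CW(\pi_2,\psi_n),\qquad (TW)|_{\RP'_n}=W|_{\RP'_n}.
\end{equation}
It is an isometry which commutes with $\RP'_n$. This is the operator of Theorem~\ref{thm:norm}.

\subsection{Local gamma factors}\label{sec2.2}

Let $\pi$ be an irreducible supercuspidal representation of $\RG_n$ and $\tau$ an irreducible generic representation of $\RG_r$. For $W\in\CW(\pi,\psi_n)$, put $\widetilde W(g)=W(w_n{}^tg^{-1})$, and likewise for $W_\tau\in\CW(\tau,\psi_r^{-1})$. Let $w_{n,r}=\mathrm{diag}(\RI_r,w_{n-r})$. We need one case of the functional equation \cite[Section~2.7]{JPSS83}:
\begin{multline}\label{eqn:FE}
\int_{\RU_r\bks\RG_r}\int_x
\widetilde W\left(\begin{pmatrix}g&0&0\\x&\RI_{n-r-1}&0\\0&0&1\end{pmatrix}w_{n,r}\right)
\widetilde W_\tau(g)|\det g|^{1-s-\frac{n-r}2}\,dx\,dg\\
=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tau,\psi)
\int_{\RU_r\bks\RG_r}W(g)W_\tau(g)|\det g|^{s-\frac{n-r}2}\,dg.
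\end{multline}
Here $\omega_\tau$ is the central character and $x$ runs over $\Mat_{(n-r-1)\times r}(F)$. By Theorem~\ref{thm:BZ}(ii), both integrals converge for all $s$.

For $\tau$ of any rank less than $n$, the $L$-factor of $\pi\times\tau$ is trivial, so $\gamma(s,\pi\times\tau,\psi)=\epsilon(s,\pi\times\tau,\psi)$ is a monomial in $q^{-s}$. If $\tau$ has supercuspidal support $\{\tau_j|\cdot|^{z_j}\}$, then by \cite[Theorem~3.1]{JPSS83},
\begin{equation}\label{eqn:mult}
\gamma(s,\pi\times\tau,\psi)=\prod_j\gamma(s+z_j,\pi\times\tau_j,\psi).
\end{equation}

\begin{lem}[{\cite[Section~3.2]{JS85}, see \cite[Lemma~3.1]{JNS15}}]\label{lem:dense}
Let $f\in\cInd_{\RU_r}^{\RG_r}(\psi_r)$. If $\int_{\RU_r\bks\RG_r}fW_\tau=0$ for every irreducible generic $\tau$ and every $W_\tau\in\CW(\tau,\psi_r^{-1})$, then $f=0$.
\end{lem}

\subsection{Central characters and conductors}

Part (i) of the next lemma adapts \cite[Corollary~2.7]{JNS15}.

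\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item If $\omega_{\pi_1}\ne\omega_{\pi_2}$, then the closure of the set of $\rho(\chi)$, with $\chi$ a unitary character of $F^\times$, contains a nontrivial subgroup of the circle.
\item If $\tau$ is irreducible, unitarizable and supercuspidal, of rank $k\le r$, then $z\mapsto\rho(\tau|\cdot|^z)$ either is constant on $\BC$ or maps the imaginary axis onto the circle.
\item Suppose that $0$ is not in the closed convex hull of $\CR$. Then $\omega_{\pi_1}=\omega_{\pi_2}$ and, for irreducible generic $\tau$ of rank $r$, the number $\rho(\tau)$ lies in $\CR$ and depends only on the inertial class of the supercuspidal support of $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
By stability (\cite[Proposition~2.7]{JS85}, in the form \cite[Proposition~2.6]{JNS15}), for every $c\in F^\times$ of sufficiently negative valuation there is a unitary $\chi$ with $\rho(\chi)=\omega_{\pi_2}(c)/\omega_{\pi_1}(c)$. These $c$ form a semigroup which generates $F^\times$ as a group. As a closed subsemigroup of the circle is a group, (i) follows. Part (ii) holds because $\rho(\tau|\cdot|^z)$ is a monomial in $q^{-z}$.

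For $\tau$ as in (ii), the induced representation $\tau\times1\times\cdots\times1$ of $\RG_r$ is irreducible and tempered, so $\rho(\tau)\rho(1)^{r-k}\in\CR$. Under the hypothesis of (iii), the central characters therefore agree and the functions in (ii) are constant. Now use \eqref{eqn:mult} and the fact that every inertial class contains an irreducible tempered representation.
\end{proof}

\section{The stabilizer of a plane and the main inequality}\label{sec3}

\subsection{Preliminary results}\label{sec3.1}

Put $r'=n-r$, which is $r$ or $r+1$, and consider the plane $\Pi=Fe_1\oplus Fe_{r+1}$. Let
\[
\Fh=\{X\in\Mat_{n\times n}(F)\mid X\Pi=0\},\qquad
Y=\{u\in\RU_n\mid ue_{r+1}=e_{r+1}\}.
\]
Then $Y=N\rtimes\RU_r$, and $Y=1+\Fy$ for a subspace $\Fy$ of $\Fh$. Let $\Gamma$ be the group of $g\in\RG_n$ such that $ge_{r+1}=e_{r+1}$ and
\[
ge_1=e_1\quad\text{if $n$ is even},\qquad ge_1\in e_1+Fe_{r+1}\quad\text{if $n$ is odd}.
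\]
It contains $Y$ and preserves $\Pi$, so it acts by conjugation on $\Fh$ and on the dual space $\Fh^*$. Through the trace form, $\Fh^*$ is the quotient of $\Mat_{n\times n}(F)$ by the matrices with image in $\Pi$. We write $\bar\xi$ for the class of a matrix $\xi$.

Define a matrix $\beta$ by $\beta e_r=\beta e_n=0$, and $\beta e_j=e_{j+1}$ for the other $j$. Then $\psi_n(1+X)=\psi(\tr\beta X)$ for $X\in\Fy$. Let $L\subset\Fh^*$ be the affine space of linear forms which agree with $\bar\beta$ on $\Fy$. It consists of the $\bar\xi$ with $\xi-\beta$ upper triangular. It is stable under $Y$, because conjugation by $Y$ does not change the superdiagonal of an element of $\Fy$.

Part (i) of the following lemma is essentially the generic case of Kronecker's normal form for pencils of matrices, known in control theory as the Brunovsk\'y form (\cite{Br70}).

\begin{lem}\label{lem:orbit}
With notation as above, the following hold.
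\begin{enumerate}[(i)]
\item The orbit $\Gamma\cdot\bar\beta$ is open in $\Fh^*$, and its complement has measure zero.
\item $Y\cdot\bar\beta=L$.
\item The stabilizer $S$ of $\bar\beta$ in $\Gamma$ is contained in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Call a matrix $\xi$ \emph{good} if
\[
e_1,\ \xi e_1,\ \ldots,\ \xi^{r-1}e_1,\ e_{r+1},\ \xi e_{r+1},\ \ldots,\ \xi^{r'-1}e_{r+1}
\]
is a basis of $F^n$. This is a Zariski open condition satisfied by $\beta$, so it is enough to show that $\bar\xi\in\Gamma\cdot\bar\beta$ for good $\xi$.

Put $\Pi_j=\Pi+\xi\Pi+\cdots+\xi^{j-1}\Pi$, with $\Pi_0=0$. There is $c\in F$, with $c=0$ for even $n$, such that $x_1=e_1+ce_{r+1}$ satisfies $\xi^rx_1\in\Pi_r$. With $z_1=e_{r+1}$, we also have $\xi^{r'}z_1\in\Pi_{r'}=F^n$. Choose $a_j,b_j\in\Pi$ with
\[
\xi^rx_1+\sum_{j=1}^r\xi^{r-j}a_j=0,\qquad
\xi^{r'}z_1+\sum_{j=1}^{r'}\xi^{r'-j}b_j=0,
\]
and define
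\begin{equation}\label{eqn:rec}
x_{j+1}=\xi x_j+a_j,\qquad z_{j+1}=\xi z_j+b_j.
\end{equation}
Then $x_{r+1}=z_{r'+1}=0$, and
\begin{equation}\label{eqn:tri}
x_j\equiv\xi^{j-1}x_1,\qquad z_j\equiv\xi^{j-1}z_1\pmod{\Pi_{j-1}}.
\end{equation}
Hence the matrix $g$ with columns $x_1,\ldots,x_r,z_1,\ldots,z_{r'}$ is invertible, and it lies in $\Gamma$. By \eqref{eqn:rec}, the image of $\xi g-g\beta$ lies in $\Pi$, that is, $\bar\xi=g\cdot\bar\beta$.

(ii) Let $\xi-\beta$ be upper triangular. Then $\xi$ preserves $F^r$, and
\[
\xi^{j-1}e_1\in e_j+F^{j-1}\quad(j\le r),\qquad
\xi^{j-1}e_{r+1}\in e_{r+j}+F^{r+j-1}\quad(j\le r').
\]
So $\xi$ is good, and in the construction above we may take $c=0$ and all $a_j\in Fe_1$. Then $x_j\in e_j+F^{j-1}$. Since $\Pi_{j-1}\subset F^{r+j-1}$, we get $z_j\in e_{r+j}+F^{r+j-1}$ from \eqref{eqn:tri}. Thus $g\in Y$.

(iii) The columns of an element $g\in S$ satisfy \eqref{eqn:rec}, with $\xi=\beta$, for some $a_j,b_j\in\Pi$, and with $x_{r+1}=0$. So $\beta^rx_1+\sum\beta^{r-j}a_j=0$. The sum of the spaces $\beta^j\Pi$ is direct, and $\beta^j$ is injective on $\Pi$ for $j<r$. Hence all $a_j$ vanish and $\beta^rx_1=0$. This forces $x_1=e_1$, and then $x_j=e_j$ for $j\le r$. As in (ii), $z_j\in e_{r+j}+F^{r+j-1}$, so $g\in Y$.
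\end{proof}

Let $\pi$ be an irreducible unitarizable supercuspidal representation of $\RG_n$. Its matrix coefficients are compactly supported modulo the centre, hence compactly supported on $\RP'_n$. For a vector $v$ of $\pi$ we may therefore put
\[
B(v)=\int_Y\langle\pi(y)v,v\rangle\,\psi_n(y)^{-1}dy.
\]

\begin{prop}\label{prop:planch}
There is a positive invariant measure $d\dot g$ on $\Gamma/Y$, independent of $\pi$, such that, for all $v$,
\[
\|v\|^2=\int_{\Gamma/Y}B(\pi(g^{-1})v)\,d\dot g.
\]
\end{prop}

\begin{proof}
Let $\Delta(g)$ be the modulus of $g\in\Gamma$ acting on $\Fh^*$. As $Y$ is a union of compact subgroups, $Y$ and $S$ are unimodular, and both $\Delta$ and the modular character of $\Gamma$ are trivial on $Y$. By Lemma~\ref{lem:orbit}, the Haar measure of $\Fh^*$ is carried by $\Gamma\cdot\bar\beta\cong\Gamma/S$, where it is $\Delta$ times an invariant measure. Similarly, the translation invariant measure on $L\cong Y/S$ is $Y$-invariant. Integrating in stages, we get
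\begin{equation}\label{eqn:stages}
\int_{\Fh^*}\Psi(\xi)\,d\xi=\int_{\Gamma/Y}\Delta(g)\int_L\Psi(g\cdot\xi)\,d\xi\,d\dot g,\qquad\Psi\in C_c^\infty(\Fh^*).
\end{equation}

For $X\in\Fh$, put $\Phi_v(X)=\langle\pi(1+X)v,v\rangle$ if $1+X$ is invertible, and $\Phi_v(X)=0$ otherwise. The invertible elements of $1+\Fh$ form a closed subgroup of $\RP'_n$, so $\Phi_v\in C_c^\infty(\Fh)$. Let $\widehat\Phi_v(\xi)=\int_\Fh\Phi_v(X)\psi(-\tr\xi X)\,dX$. Since $\Phi_v(gXg^{-1})=\Phi_{\pi(g^{-1})v}(X)$, we have
\[
\Delta(g)\,\widehat\Phi_v(g\cdot\xi)=\widehat\Phi_{\pi(g^{-1})v}(\xi).
\]
With dual measures, Fourier inversion gives
\[
\int_{\Fh^*}\widehat\Phi_v=\Phi_v(0)=\|v\|^2,\qquad
\int_L\widehat\Phi_v=\int_\Fy\Phi_v(X)\psi(-\tr\beta X)\,dX=B(v).
\]
Now take $\Psi=\widehat\Phi_v$ in \eqref{eqn:stages}.
\end{proof}

\subsection{The operators attached to lines}\label{sec3.2}

Suppose that $\omega_{\pi_1}=\omega_{\pi_2}$. Then the operator $T$ of \eqref{eqn:T} commutes with the whole stabilizer of the line $Fe_1$. So for each line $\ell$ in $F^n$ we can define an isometry
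\[
T_\ell=R_gTR_g^{-1},\qquad\text{where }\ell=gFe_1.
\]
We have $R_gT_\ell=T_{g\ell}R_g$ for all $g\in\RG_n$. For fixed $W$, the vector $T_\ell W$ is a locally constant function of $\ell$, by smoothness.

In the rest of Section~\ref{sec3.2} we assume that $0$ is not in the closed convex hull of $\CR$, so that Lemma~\ref{lem:basic}(iii) applies. Write $\CS=\CS_{r+1}$. For $W\in\CW(\pi_i,\psi_n)$, define $f_W\in\CS$ by
\[
f_W(p)=W(p)\,|\det p|^{-\frac{n-r-1}2},\qquad p\in\RP_{r+1}.
\]

\begin{lem}\label{lem:A}
For each line $\ell\subset\Pi$ other than $Fe_1$, there is an operator $A_\ell$ on $\CS$ such that $f_{T_\ell W}=A_\ell f_W$ for all $W\in\CW(\pi_1,\psi_n)$. The space $\CS$ is the orthogonal direct sum of the eigenspaces of $A_\ell$, and the eigenvalues lie in $\CR$.
\end{lem}

\begin{proof}
First let $\ell=Fe_{r+1}$. The element $w=w_nw_{n,r}$ sends $e_{r+1}$ to $e_1$, so $R_wT_\ell W=TR_wW$. Thus $W$ and $T_\ell W$ agree on $\RP'_nw$. For $p\in\RP_n$ we have $\widetilde W(pw_{n,r})=W(w_n{}^tp^{-1}w_n\cdot w)$, so the left side of \eqref{eqn:FE} is the same for $W$ and for $T_\ell W$. Taking $s=\frac12$, we obtain
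\begin{equation}\label{eqn:ratio}
\int_{\RU_r\bks\RG_r}f_{T_\ell W}\,W_\tau=\rho(\tau)\int_{\RU_r\bks\RG_r}f_W\,W_\tau
\end{equation}
for all irreducible generic $\tau$ and all $W_\tau$.

As a representation of $\RG_r$, the space $\CS$ is the direct sum of its Bernstein components (\cite{B84}). They are mutually orthogonal, because passage to the Hermitian dual preserves inertial classes. The functional $f\mapsto\int fW_\tau$ factors through a map to the contragredient $\widetilde\tau$, so it vanishes on every component except that of $\widetilde\tau$. Let $A_\ell$ act on this component by the scalar $\rho(\tau)$, which is well defined and lies in $\CR$ by Lemma~\ref{lem:basic}(iii). Then $f_{T_\ell W}=A_\ell f_W$, by \eqref{eqn:ratio} and Lemma~\ref{lem:dense}.

Each of the other lines is $uFe_{r+1}$ for some $u\in\RU_{r+1}$. As $f_{R_uW}=R_uf_W$ and $R_u$ is unitary on $\CS$, we may take $A_\ell=R_uA_{Fe_{r+1}}R_u^{-1}$.
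\end{proof}

For a compact open subgroup $C$ of $\RU_r$, let $\mathbf e_C=\vol(C)^{-1}\int_C\psi_n(u)^{-1}R_u\,du$.

\begin{lem}\label{lem:B}
There is a constant $\kappa\ge0$, the same for $i=1$ and $i=2$, such that for each $W\in\CW(\pi_i,\psi_n)$ and all sufficiently large $C$,
\[
B(W)=\kappa\vol(C)\,\|f_{\mathbf e_CW}\|^2.
\]
\end{lem}

\begin{proof}
On $\CW(\pi_i,\psi_n)$, consider the form
\[
h_i(W,W')=\int_N\langle R_uW,W'\rangle\,\psi_n(u)^{-1}du.
\]
It is positive semidefinite, since $N$ is an increasing union of compact open subgroups, and it factors through the $(N,\psi_n)$-coinvariants in each variable. The nonzero map $W\mapsto f_W$ also factors through the coinvariants. For $p\in\RP_{r+1}$ we have
\[
f_{R_pW}=|\det p|^{\frac{n-r-1}2}R_pf_W,\qquad
h_i(R_pW,R_pW')=|\det p|^{n-r-1}h_i(W,W').
\]
By Theorem~\ref{thm:BZ}, the map $W\mapsto f_W$ therefore identifies the coinvariants with $\CS$, and $h_i$ becomes a $\RP_{r+1}$-invariant form on $\CS$. So $h_i(W,W')=\kappa_i\langle f_W,f_{W'}\rangle$, with $\kappa_i\ge0$.

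For $\ell=Fe_{r+1}$, the isometry $T_\ell$ commutes with $N$, so $h_2(T_\ell W,T_\ell W)=h_1(W,W)$. Also $\|f_{T_\ell W}\|=\|f_W\|$, by Lemma~\ref{lem:A}. Hence $\kappa_1=\kappa_2=:\kappa$. Finally, as $Y=N\rtimes\RU_r$,
\[
B(W)=\kappa\int_{\RU_r}\langle R_uf_W,f_W\rangle\,\psi_n(u)^{-1}du,
\]
and the integral may be restricted to any sufficiently large $C$. The lemma follows because $\mathbf e_C$ is an orthogonal projection on $\CS$.
\end{proof}

\begin{prop}\label{prop:key}
Assume that $0$ is not in the closed convex hull of $\CR$, and let $W\in\CW(\pi_1,\psi_n)$.
\begin{enumerate}[(i)]
\item For any lines $\ell_1,\ell_2$ and any $c\in\BC$,
\[
\|T_{\ell_1}W-T_{\ell_2}W\|\le2\sup_{z\in\CR}|z-c|\cdot\|W\|.
\]
\item If $\CR$ lies in an arc of length $\theta<\bpi$, and the lines $\ell_1,\ldots,\ell_k$ lie in a common plane, then
\[
\|T_{\ell_1}W+\cdots+T_{\ell_k}W\|\ge k\cos\tfrac\theta2\cdot\|W\|.
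\]
\end{enumerate}
\end{prop}

\begin{proof}
After conjugation we may assume, in both parts, that the lines lie in $\Pi$. We prove (ii) for all choices of lines in $\Pi$ at once, in three steps. Put $X=\sum_jT_{\ell_j}$ and $a=k\cos\frac\theta2$.

{\bf Step (1).} \emph{We have $\|f_{XW}\|\ge a\|f_W\|$ for all $W$.} By local constancy, we may move the lines slightly within $\Pi$, without changing $XW$, so that none of them is $Fe_1$. Let $\zeta$ be the midpoint of the arc. By Lemma~\ref{lem:A},
\[
\Re\langle\zeta^{-1}f_{XW},f_W\rangle=\sum_j\Re\langle\zeta^{-1}A_{\ell_j}f_W,f_W\rangle\ge a\|f_W\|^2,
\]
and we apply the Cauchy--Schwarz inequality.

{\bf Step (2).} \emph{We have $B(XW)\ge a^2B(W)$ for all $W$.} The group $\RU_r$ fixes $\Pi$ pointwise, so $X$ commutes with $\mathbf e_C$. Apply Step~(1) to $\mathbf e_CW$ and use Lemma~\ref{lem:B}, with $C$ large enough for both $W$ and $XW$.

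{\bf Step (3).} For $g\in\Gamma$ we have $R_g^{-1}XW=\sum_jT_{g^{-1}\ell_j}R_g^{-1}W$, and the lines $g^{-1}\ell_j$ again lie in $\Pi$. So $B(R_g^{-1}XW)\ge a^2B(R_g^{-1}W)$, by Step~(2). Integrating over $\Gamma/Y$, and using Proposition~\ref{prop:planch} for $\pi_2$ and for $\pi_1$, we get $\|XW\|\ge a\|W\|$.

For (i), put $X=T_{\ell_1}-T_{\ell_2}$ and $a=2\sup_{z\in\CR}|z-c|$. Each operator $A_{\ell}-c$ has norm at most $\frac a2$, so $\|f_{XW}\|\le a\|f_W\|$, as in Step~(1). Steps~(2) and~(3) then apply with the inequalities reversed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:norm}}

Let $T$ be as in \eqref{eqn:T}. Suppose first that $0$ lies in the closed convex hull of $\CR$. For every $c$ there is then a point $z$ in the closure of $\CR$ with $\Re(z\bar c)\le0$, and so $|z-c|\ge1$. The right side of \eqref{eqn:norm} is thus at least $2$, and the left side is at most $2$. Otherwise, we have
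\[
\|R_gT-TR_g\|=\|T_{gFe_1}-T_{Fe_1}\|,
\]
and \eqref{eqn:norm} follows from Proposition~\ref{prop:key}(i). \qed

\section{The gap between inequivalent supercuspidals}\label{sec4}

\subsection{Maximal simple types}

By Bushnell and Kutzko (\cite[Sections~6.2 and~8.4]{BK93}), $\pi_1$ contains a maximal simple type $(J,\lambda)$. Here $J$ is a compact open subgroup, $\lambda$ is an irreducible representation of $J$, and every irreducible representation of $\RG_n$ which contains $\lambda$ is an unramified twist of $\pi_1$. Moreover $\pi_1\cong\cInd_{\bJ}^{\RG_n}(\Lambda)$, with $\bJ$ open and compact modulo the centre. Either pair may be replaced by a conjugate.

\begin{prop}\label{prop:inertial}
If $\CR$ lies in an arc of length $\theta<2\arctan\sqrt q$, then $\pi_2$ is an unramified twist of $\pi_1$.
\end{prop}

\begin{proof}
Suppose not. We may assume that $J\subset\bK=\GL_n(\Fo_F)$. Let $W$ be a unit vector in the $\lambda$-isotypic part of $\CW(\pi_1,\psi_n)$, and let $d\ell$ be the $\bK$-invariant probability measure on the set of lines. The operator $\int T_\ell\,d\ell$ commutes with $\bK$, and $\pi_2$ does not contain $\lambda$. Hence $\int T_\ell W\,d\ell=0$.

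Each line has a reduction, which is a line in $\Fk_F^n$. The ordered pairs of lines with distinct reductions form a single $\bK$-orbit, of measure $\nu>0$, say. Let $b$ be the mean of $\langle T_\ell W,T_{\ell'}W\rangle$ over this orbit. With $D$ running over the fibres of the reduction map, we have
\[
0=\Bigl\|\int T_\ell W\,d\ell\Bigr\|^2=\sum_D\Bigl\|\int_DT_\ell W\,d\ell\Bigr\|^2+\nu b,
\]
so $b\le0$. Choose lines $\ell_0,\ldots,\ell_q$ in $\Pi$ with distinct reductions. By Proposition~\ref{prop:key}(ii),
\[
(q+1)^2\cos^2\tfrac\theta2\le\int_{\bK}\Bigl\|\sum_{j=0}^qT_{g\ell_j}W\Bigr\|^2dg=(q+1)+q(q+1)b\le q+1,
\]
where $\bK$ has volume $1$. This says that $\theta\ge2\arctan\sqrt q$, a contradiction.
\end{proof}

\begin{lem}\label{lem:twist}
Suppose that $\pi_2=\pi_1\otimes(\eta\circ\det)$, with $\eta$ unramified and $\eta^n=1$, and that $\pi_2\not\cong\pi_1$. Then there are a nonzero $W$, a line $\ell$ and an angle $\vartheta$, with $\bpi(1-\frac1m)\le\vartheta\le\bpi$, such that $T_\ell W=e^{i\vartheta}\,TW$.
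\end{lem}

\begin{proof}
By \cite[Proposition~1.6]{BH98}, we may assume that $\Hom_{\RU_n\cap\bJ}(\Lambda,\psi_n)\ne0$. The space of $W\in\CW(\pi_1,\psi_n)$ supported in $\RU_n\bJ$ is then nonzero, and it is stable under $\bJ$. We have $\RP'_n\cap\RU_n\bJ=\RU_n(\RP'_n\cap\bJ)$, and $\eta\circ\det$ is trivial on this set because $\RP'_n\cap\bJ$ is compact. So $TW=(\eta\circ\det)\cdot W$ for all such $W$. It follows that
\[
T_{gFe_1}W=\eta(\det g)\,TW,\qquad g\in\bJ.
\]
The order $m'$ of $\eta\circ\det$ on $\bJ$ divides $n$. It is greater than $1$, since $\pi_2\cong\cInd_\bJ^{\RG_n}(\Lambda\otimes\eta\circ\det)$ is not equivalent to $\pi_1$. Choose $g$ with $\eta(\det g)=e^{i\vartheta}$, where $\vartheta=\frac{2\bpi}{m'}[\frac{m'}2]$. If $m'$ is even then $\vartheta=\bpi$. If $m'$ is odd then $m'\ge m$ and $\vartheta=\bpi(1-\frac1{m'})$.
\end{proof}

\subsection{Langlands parameters}

Let $\RW_F$ be the Weil group of $F$ and $\CP$ its wild inertia subgroup. The local Langlands correspondence (\cite{LRS93,HT01,H00}) matches irreducible unitarizable supercuspidal representations of $\RG_k$ with irreducible unitary $k$-dimensional representations of $\RW_F$, and it preserves gamma factors of pairs. Let $\phi_i$ correspond to $\pi_i$. For a semisimple representation $V$ of $\RW_E$, with $E/F$ finite and separable, write $\epsilon(V)=\epsilon(\frac12,V,\psi\circ\tr_{E/F})$, and let $\Sw(V)$ be the Swan conductor. If $\sigma$ corresponds to the supercuspidal support of $\tau$, with $\dim\sigma\le r$, then $\phi_i\otimes\sigma$ has no unramified constituent, and
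\[
\rho(\tau)=\frac{\epsilon(\phi_1\otimes\sigma)}{\epsilon(\phi_2\otimes\sigma)}=:\rho(\sigma).
\]
By our choice of $\psi$, if $\phi_1=\phi_2\otimes\eta$ with $\eta$ unramified, then
\begin{equation}\label{eqn:unr}
\rho(\sigma)=\eta(\varpi_F)^{\Sw(\phi_2\otimes\sigma)}.
\end{equation}
The \emph{slope} of an irreducible $V$ is $\Sw(V)/\dim V$. If two irreducible representations have different slopes, then all constituents of their tensor product have the larger slope.

\subsection{Proof of Theorem~\ref{thm:gap}}

(i) Let $\theta$ be the length of the arc. By Lemma~\ref{lem:basic}(iii) and Proposition~\ref{prop:inertial}, $\pi_2=\pi_1\otimes(\eta\circ\det)$, with $\eta$ unramified and $\eta^n=1$. Suppose that $\pi_2\not\cong\pi_1$, and take $W,\ell,\vartheta$ from Lemma~\ref{lem:twist}. Proposition~\ref{prop:key}(ii), for the two lines $Fe_1$ and $\ell$, gives
\[
2\cos\tfrac\theta2\le|1+e^{i\vartheta}|=2\cos\tfrac\vartheta2.
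\]
So $\theta\ge\vartheta\ge\bpi(1-\frac1m)$, contrary to the hypothesis.

(ii) Put $l=m$ if $m$ is finite and $l=2$ otherwise, and let $E/F$ be unramified of degree $d=n/l$. Let $\varsigma$ be an irreducible unitary representation of $\RW_E$ of dimension $l$ with $\Sw(\varsigma)=1$; these exist by \cite[Section~2]{BH14b}. Let $\chi$ be a unitary character of $E^\times$, trivial on $1+\Fp_E^2$, whose $d$ Galois conjugates have distinct nontrivial restrictions to $1+\Fp_E$. The ramification group $\RW^1_E=\RW^1_F$, in the upper numbering, acts trivially in $\varsigma$, and the conjugates of $\chi$ are distinct on it. So
\[
\phi_2=\Ind_{E/F}(\chi\otimes\varsigma)
\]
is irreducible. Put $\phi_1=\phi_2\otimes\eta$, where $\eta$ is unramified and $\eta(\varpi_F)=e^{2\bpi i/n}$.

Let $\sigma$ be semisimple of dimension at most $r$, and put $V=\chi\otimes\sigma|_{\RW_E}$, so that $\Sw(\phi_2\otimes\sigma)=d\,\Sw(\varsigma\otimes V)$. The $d$ conjugates of $\chi^{-1}|_{\RW^1_F}$ occur in $\sigma$ with equal multiplicity. Hence the constituents of $V$ of slope less than $1$ have total dimension at most $r/d\le l/2$. Since Swan conductors are integers, each irreducible constituent $V'$ of $V$ is therefore either tame or of slope greater than $1/l$. In the first case $\Sw(\varsigma\otimes V')=\dim V'$, and in the second case $\Sw(\varsigma\otimes V')=l\,\Sw(V')$. By \eqref{eqn:unr},
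\[
\rho(\sigma)=e^{2\bpi ij/l},\qquad\text{where }0\le j=\dim V^{\CP}\le\left[\tfrac l2\right].
\]
So $\CR$ lies in an arc of length $\frac{2\bpi}l[\frac l2]=\bpi(1-\frac1m)$. For $\sigma=\Ind_{E/F}(\chi^{-1})$ we have $j=1$ and $\rho(\sigma)\ne1$, so $\phi_1\not\cong\phi_2$. \qed

\medskip
Corollary~\ref{cor:exact} follows, because $2\arctan\sqrt q\ge\bpi(1-\frac1m)$ exactly when $q\ge\cot^2\frac\bpi{2m}$, and $2\arctan\sqrt3=\frac{2\bpi}3$.

\begin{rmk}\label{rmk:sharp}
For the pair just constructed, \eqref{eqn:norm} is an equality between nonzero numbers. Indeed, put $\theta=\bpi(1-\frac1m)$. An arc of length $\theta$ lies in a disc of radius $\sin\frac\theta2$, so the right side is at most $2\sin\frac\theta2$. By Lemma~\ref{lem:twist}, the left side is at least $|1-e^{i\vartheta}|\ge2\sin\frac\theta2$.
\end{rmk}

\section{Supercuspidal twists}\label{sec5}

In this section we assume the hypothesis of Theorem~\ref{thm:cusp}. With $\delta=2\arcsin\frac1{20}<0.1001$, it reads
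\begin{equation}\label{eqn:hyp}
|\arg\rho(\sigma)|\le\delta\qquad\text{for all irreducible unitary $\sigma$ with $\dim\sigma\le r$}.
\end{equation}
We will show that this improves to a bound proportional to $\dim\sigma/n$.

\subsection{Tame twists}

We use the inductivity of local constants in dimension zero, together with two further facts.

The first is Clifford theory for $\CP$ (\cite[Sections~1.2--1.4]{BH14a}). The stabilizer in $\RW_F$ of an irreducible representation $\alpha$ of $\CP$ is $\RW_E$, for a finite tame extension $E/F$, and $\alpha$ extends to a unitary representation $\tilde\alpha$ of $\RW_E$. The map
\begin{equation}\label{eqn:cliff}
t\mapsto\Ind_{E/F}(\tilde\alpha\otimes t)
\end{equation}
is a bijection from irreducible tame representations of $\RW_E$ to irreducible representations of $\RW_F$ containing $\alpha$, and $t$ is recovered as the multiplicity space of $\alpha$. Let $E_h/E$ be unramified of degree $h$, with residue field $\Fk_h$. The irreducible tame $t$ of dimension $h$ are induced from the tame characters of $E_h^\times$ which are \emph{regular} on $\Fk_h^\times$, that is, have $h$ distinct conjugates.

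The second is a case of a theorem of Deligne and Henniart (\cite[Th\'eor\`eme~4.6]{DH81}). If $V$ is a semisimple representation of $\RW_E$ with $V^\CP=0$, then there is $c_V\in E^\times$ such that, for all semisimple tame $t$,
\begin{equation}\label{eqn:DH}
\epsilon(V\otimes t)=\det t(c_V)\,\epsilon(V)^{\dim t}.
\end{equation}

\begin{lem}\label{lem:power}
Let $\sigma$ be irreducible and unitary, of dimension $k\le r$. Suppose either that $(\phi_i\otimes\sigma)^\CP=0$ for $i=1,2$, or that $\phi_1$ is an unramified twist of $\phi_2$. Then $|\arg\rho(\sigma)|\le4\delta k/n$.
\end{lem}

\begin{proof}
Write $\sigma=\Ind_{E/F}(\tilde\alpha\otimes t)$, and let $1\le j\le r/k$. There is an irreducible tame $t'$ of dimension $h=j\dim t$ with $\det t'=(\det t)^j$. To see this, put $Q=|\Fk_E|$ and let $\chi_0$ generate the character group of $\Fk_h^\times$. The characters $\chi_0^a$ with $1\le a\le Q-1$ are regular, since a nonregular exponent is a multiple of $(Q^h-1)/(Q^{h'}-1)>Q$ for some proper divisor $h'$ of $h$. Their restrictions exhaust the characters of $\Fk_E^\times$. So the determinant can be prescribed on units, and an unramified twist adjusts it at $\varpi_E$.

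The representation $\sigma'=\Ind_{E/F}(\tilde\alpha\otimes t')$ is irreducible and unitary, of dimension $jk$, and $\rho(\sigma')=\rho(\sigma)^j$. In the first case, this follows from inductivity and \eqref{eqn:DH}, with $V=\phi_i|_{\RW_E}\otimes\tilde\alpha$. In the second it follows from \eqref{eqn:unr}, as the Swan conductor depends only on the restriction to $\CP$. So $|\arg(\rho(\sigma)^j)|\le\delta$ for all $j\le[r/k]$. As $2\delta<\bpi$, induction on $j$ gives $|\arg\rho(\sigma)|\le\delta/[r/k]$. Finally, $[r/k]=[\frac n{2k}]\ge\frac n{4k}$.
\end{proof}

\subsection{Kloosterman sums}

Let $d_i$ be the multiplicity in $\phi_i$ of an irreducible constituent of $\phi_i|_\CP$.

\begin{lem}\label{lem:Kl}
If $d_1\ge20$ or $d_2\ge20$, then $\phi_1$ is an unramified twist of $\phi_2$.
\end{lem}

\begin{proof}
Suppose not. By symmetry, we may assume that $d=d_1\ge20$. Put $h=[\frac d2]\ge10$. Let $\alpha$ be a constituent of $\phi_1|_\CP$, with $E$ and $\tilde\alpha$ as above, and put $Q=|\Fk_E|$. Write
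\[
\phi_i|_{\RW_E}\otimes\tilde\alpha^\vee=t_i\oplus V_i,
\]
where $t_i$ is tame and $V_i^\CP=0$. Then $t_1\ne0$. If $t_i\ne0$, then $\phi_i=\Ind_{E/F}(\tilde\alpha\otimes t_i)$ and $t_i=\Ind_{E_d/E}(\xi_i)$, for a tame unitary character $\xi_i$. By our supposition, either $t_2=0$, or the characters of $\Fk_d^\times$ given by $\xi_1$ and $\xi_2$ are not conjugate over $\Fk_E$.

As $E/F$ is tame, $\psi\circ\tr_{E/F}$ induces a nontrivial character $\bar\psi$ of $\Fk_E$. Let $M=\Fk_d\otimes_{\Fk_E}\Fk_h$, an \'etale algebra of degree $d$ over $\Fk_h$. When $t_i\ne0$ we define, for $y\in\Fk_h^\times$ and a character $\chi$ of $\Fk_h^\times$,
\[
K_i(y)=\sum_{\substack{x\in M^\times\\ \RN_{M/\Fk_h}x=y}}\xi_i^{-1}(\RN_{M/\Fk_d}x)\,\bar\psi(\tr_{M/\Fk_E}x),
\qquad
g_i(\chi)=Q^{-\frac{dh}2}\sum_y\chi^{-1}(y)K_i(y).
\]
If $t_2=0$, we put $g_2=1$. Each $g_i(\chi)$ is a product of normalized Gauss sums, so $|g_i(\chi)|\le1$.

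Let $\chi$ be regular. Extend it to a tame character of $E_h^\times$ trivial on $\varpi_E$, and put $t_\chi=\Ind_{E_h/E}(\chi)$ and $\sigma_\chi=\Ind_{E/F}(\tilde\alpha^\vee\otimes t_\chi)$. Then $\sigma_\chi$ is irreducible and unitary, of dimension $hn/d\le r$. If $t_i\neq0$, then $t_i\otimes t_\chi$ is a sum of representations induced from tame characters of the factors of $E_d\otimes_EE_h$, and these characters are ramified because $h\ne d$. Their local constants are normalized Gauss sums (\cite[Section~23.5]{BH06}). Thus $\epsilon(t_i\otimes t_\chi)$ equals $g_i(\chi)$, up to a factor of absolute value $1$ which is independent of $\chi$. Applying \eqref{eqn:DH} to $V_1$ and $V_2$, we find $c\in\Fk_E^\times$ and $\zeta$ of absolute value $1$ such that, for all regular $\chi$,
\[
\rho(\sigma_\chi)=\zeta\,\chi(c)\,g_1(\chi)\overline{g_2(\chi)}.
\]

Let $\Sigma$ be the mean of $\chi(c)g_1(\chi)\overline{g_2(\chi)}$ over all characters $\chi$ of $\Fk_h^\times$. At most $\sum_{j\le h/2}(Q^j-1)\le2(Q^{h/2}-1)$ of them are nonregular, a proportion of at most $2Q^{-h/2}$. Since $|\rho(\sigma_\chi)-1|\le\frac1{10}$ for the others,
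\begin{equation}\label{eqn:lower}
|\Sigma|\ge\tfrac9{10}-4Q^{-h/2}.
\end{equation}
On the other hand, by orthogonality of characters,
\[
\Sigma=Q^{-\frac{dh}2}K_1(c)\quad\text{if }t_2=0,\qquad
\Sigma=Q^{-dh}\sum_yK_1(cy)\overline{K_2(y)}\quad\text{if }t_2\ne0.
\]
By results of Deligne and Katz (\cite[Theorems~4.1.1 and~7.4.1, and Section~8.8]{K88}), $K_i$ is, up to sign, the trace function of a lisse sheaf $\CK_i$ on $\mathbb G_m$ over $\Fk_h$, which is geometrically irreducible of rank $d$ and pure of weight $d-1$. All its slopes at $\infty$ are $1/d$. It is tame at $0$, and the characters of its monodromy there are given by the conjugates of $\xi_i^{-1}|_{\Fk_d^\times}$ over $\Fk_E$.

If $t_2=0$, purity gives $|\Sigma|\le dQ^{-h/2}$. If $t_2\ne0$, then $[\times c]^*\CK_1$ and $\CK_2$ have different monodromy at $0$, so the sheaf $[\times c]^*\CK_1\otimes\CK_2^\vee$, of weight $0$, has $H^0_c=H^2_c=0$. By the Euler--Poincar\'e formula, the dimension of its $H^1_c$ is its Swan conductor at $\infty$, which is at most $d^2\cdot\frac1d=d$. Deligne's theorem (\cite{D80}) again gives $|\Sigma|\le Q^{-dh}\cdot Q^{h(d-1)}\cdot dQ^{h/2}=dQ^{-h/2}$. Comparing with \eqref{eqn:lower}, we obtain
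\[
\tfrac9{10}\le(d+4)Q^{-h/2}\le(2h+5)2^{-h/2}\le\tfrac{25}{32},
\]
which is false.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cusp}}

We claim that every irreducible unitary $\sigma$ of dimension $k\le r$ satisfies
\begin{equation}\label{eqn:linear}
|\arg\rho(\sigma)|\le19\,\delta k/n.
\end{equation}
This is clear when Lemma~\ref{lem:power} applies. Otherwise, $\phi_1$ is not an unramified twist of $\phi_2$, so $d_1,d_2\le19$ by Lemma~\ref{lem:Kl}. Moreover, for some $i$, the restriction $\sigma|_\CP$ contains the dual of a constituent of $\phi_i|_\CP$. By \eqref{eqn:cliff}, $k$ is then a multiple of $n/d_i$. So $k\ge n/19$, and \eqref{eqn:linear} follows from \eqref{eqn:hyp}.

Now let $\tau$ be an irreducible tempered representation of $\RG_r$, with supercuspidal support $\{\tau_j|\cdot|^{z_j}\}$, where the $\tau_j$ are unitarizable. By \eqref{eqn:hyp} and Lemma~\ref{lem:basic}(ii), $\rho(\tau_j|\cdot|^{z_j})=\rho(\tau_j)$. Hence \eqref{eqn:mult} and \eqref{eqn:linear} give $|\arg\rho(\tau)|\le19\,\delta r/n\le19\,\delta/2$. So $\CR$ lies in an arc of length
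\[
19\,\delta<1.91<2\arctan\sqrt2<\tfrac{2\bpi}3,
\]
and $\pi_1\cong\pi_2$ by Theorem~\ref{thm:gap}(i). \qed

\begin{rmk}\label{rmk:end}
It is natural to ask whether $\theta(n,F)=\bpi(1-\frac1m)$ for all $n$ and $F$. When $n$ is a power of $2$, or $q<\cot^2\frac\bpi{2m}$, we have proved only that
\[
2\arctan\sqrt q\le\theta(n,F)\le\bpi\left(1-\tfrac1m\right).
\]
For $n$ a power of $2$, the two bounds differ by less than $2q^{-1/2}$. The loss occurs in Proposition~\ref{prop:inertial}, where a plane offers only $q+1$ lines with distinct reductions. We make no claim that the constant $\frac1{10}$ in Theorem~\ref{thm:cusp} is optimal.
\end{rmk}

\end{document}
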